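\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Sym}{\operatorname{Sym}}

\begin{document}

\title{Symplectic surfaces, configurations of Lagrangian spheres and minimal intersection}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We show that a symplectic surface of any genus with positive Chern number in a closed symplectic $4$-manifold can be Hamiltonian isotoped to intersect a Lagrangian sphere minimally. The condition is optimal: there is a counterexample for every genus and every non-positive Chern number. Minimal intersection can be achieved simultaneously with all the spheres of an $A_n$ configuration, and with those of a $D_n$ or $E_n$ configuration under a sign condition. It can fail for two spheres meeting along a circle. This extends a theorem of Li and Wu on symplectic spheres, and answers their question about intersecting Lagrangian spheres.
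\end{abstract}

\tableofcontents

\section{Introduction}

Given a symplectic surface and a Lagrangian sphere in a closed symplectic $4$-manifold $(M,\omega)$, one would like to cancel intersection points of opposite signs while keeping the surface symplectic. Building on work of Hind \cite{Hind}, Welschinger \cite{Wel} and Evans \cite{Evans}, Li and Wu proved that this is possible for symplectic spheres of square at least $-1$ (\cite{LW}, Theorem 1.1). For higher genus and $b^+=1$ they produced minimal representatives of large multiples of a class, with no statement about isotopy (\cite{LW}, Theorem 1.2). Their argument allows several disjoint Lagrangian spheres, and in Remark 3.12 they ask what happens when the spheres intersect.

We treat both higher genus and intersecting spheres. Surfaces are closed, connected, embedded and oriented. Two surfaces intersect \emph{minimally} if they are transverse and all their intersection points have the same sign. The symplectic canonical class is denoted by $K_\omega$.

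\begin{definition}
An \emph{ADE configuration} $\LL=\bigcup L_i$ is a finite union of Lagrangian spheres, any two of which are disjoint or meet transversely at one point, whose intersection graph is a disjoint union of Dynkin diagrams of types $A$, $D$, $E$. A component of type $A_n$ is called a \emph{chain}.

A component is \emph{coherent} with a class $A\in H_2(M;\ZZ)$ if its spheres can be oriented so that $L_i\cdot L_j\geq0$ for $i\neq j$ and $A\cdot L_i\geq 0$ for all $i$. We call $\LL$ \emph{admissible} for $A$ if every component of type $D$ or $E$ is coherent with $A$.
\end{definition}

A disjoint union of chains, in particular a single sphere, is admissible for every class. Any ADE configuration is admissible for the classes orthogonal to it.

\begin{theorem}\label{main}
Let $C$ be a symplectic surface of any genus in $(M,\omega)$ with $K_\omega([C])<0$, and let $\LL$ be an ADE configuration admissible for $[C]$. Then $C$ is Hamiltonian isotopic to a surface which intersects every sphere of $\LL$ minimally.
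\end{theorem}

For a sphere, $K_\omega([C])<0$ means $[C]^2\geq-1$, so the theorem of Li and Wu is the case of genus zero and disjoint Lagrangian spheres. In a symplectic Del Pezzo surface every symplectic surface satisfies the hypothesis.

The inequality cannot be weakened in any genus, and some restriction on the way the Lagrangian spheres meet is necessary.

\begin{theorem}\label{sharp}
\begin{enumerate}
\item For all integers $g\geq0$ and $k\geq 0$ there is a closed symplectic $4$-manifold containing a Lagrangian sphere $L$ and a symplectic surface $C$ of genus $g$, with $K_\omega([C])=k$ and $C\cdot L=0$, such that no surface homotopic to $C$ is disjoint from $L$.
\item The monotone $\CC P^2\#4\overline{\CC P}^2$ contains two Lagrangian spheres $L,L'$ meeting along a circle and a symplectic $(-1)$-sphere $C$, with $C\cdot L=C\cdot L'=0$, such that no surface homologous to $C$ is disjoint from $L\cup L'$.
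\end{enumerate}
\end{theorem}

When $b^+=1$ we obtain a homological statement with no condition on $K_\omega(A)$. Let $\EE_\omega$ be the set of classes of symplectic $(-1)$-spheres, put $d(A)=\frac12(A^2-K_\omega(A))$, and let $GT(A)$ be Taubes' count of curves through $d(A)$ points \cite{Taubes}.

\begin{theorem}\label{general}
Suppose $b^+(M)=1$, $A^2>0$, $A\cdot E\geq0$ for all $E\in\EE_\omega$, and $GT(A)\neq0$. If $\LL$ is an ADE configuration admissible for $A$, then $A$ is represented by a symplectic surface intersecting every sphere of $\LL$ minimally.
\end{theorem}

The large multiples in Theorem 1.2 of \cite{LW} satisfy these conditions, by Proposition 3.5 there. For a single sphere in a rational or ruled manifold, Remark 3.11 of \cite{LW} already indicates when the multiple can be dropped.

Finally, the displacement given by Theorem \ref{main} is unique.

\begin{theorem}\label{unique}
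Let $\LL$ be an ADE configuration, possibly empty. Let $C_0,C_1\subset M\setminus\LL$ be symplectic surfaces in the same class $A\in H_2(M;\ZZ)$ with $K_\omega(A)<0$. Then $C_0$ and $C_1$ are related by a Hamiltonian isotopy supported in $M\setminus\LL$.
\end{theorem}

For empty $\LL$ this is a form of the symplectic isotopy problem, and it serves here as a tool for Theorem \ref{main}. In $\CC P^2$ the problem was solved up to degree $17$ by Siebert and Tian \cite{ST}, and in all degrees by Gu and by Li, Li and Sun (see \cite{LLS}). We give a complete proof of the relative statement, independent of these results.

The proof of Theorem \ref{main} does not use neck-stretching. We make the Lagrangian spheres holomorphic for an almost complex structure which $\omega$ tames away from them, so that positivity of intersections gives minimality. This can only work for coherent configurations. An arbitrary chain is handled by collapsing it onto a coherent one. To produce curves in the isotopy class of $C$, we restrict Taubes' count to that isotopy class and compute it from the divisors which the other curves cut out on $C$.

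Several ingredients come from earlier work. Perturbing $\omega$ to make a Lagrangian symplectic is an idea of Gompf \cite{Gompf}, and Lagrangian spheres are traded for symplectic $(-2)$-spheres in \cite{BLW} and \cite{DLW}. Our dimension estimate is a variant of those of Biran \cite{Biran} and McDuff and Opshtein (\cite{MO}, Theorem 1.2.7(v)), who find embedded curves meeting symplectic $(-2)$-spheres positively. The coherent case of Theorem \ref{general} is close to their results. The model for chains is that of Khovanov and Seidel \cite{KS}. The relation we use in the cohomology of a symmetric product is Macdonald's \cite{Mac}. Abel--Jacobi maps were applied to curve counting, on the fibers of a pencil, by Donaldson and Smith \cite{DS}.

One case is left open: we do not know whether the sign condition on components of type $D$ and $E$ can be removed.

\section{Geometry of Lagrangian configurations}

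\subsection{Neighborhoods and isotopies}

\begin{lemma}\label{soft}
\begin{enumerate}
\item Two ADE configurations with the same graph, oriented so that all double points are positive, have neighborhoods which are symplectomorphic by a map matching the oriented spheres.
\item A smooth family of ADE configurations, or of symplectic surfaces, is induced by a Hamiltonian isotopy supported near the union of the family.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) At each double point take a Darboux chart in which the branches are the two coordinate Lagrangian planes. We may prescribe the orientation of one branch in the chart, and the sign of the double point then determines that of the other. The resulting local identifications extend to orientation preserving diffeomorphisms between corresponding spheres. Now apply Weinstein's neighborhood theorem relative to the charts.

(2) The velocity of a Lagrangian sphere $L_i$ is an exact $1$-form $dh_i$ on it. Since the graph is a forest, we can choose the constants so that the $h_i$ agree at the double points. By transversality they extend to a function on $M$, which is the required Hamiltonian. For symplectic surfaces, write the velocity as a section $\xi$ of the symplectic normal bundle. Take a Hamiltonian vanishing on the surface whose differential along it is $\iota_\xi\omega$.
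\end{proof}

\subsection{Good almost complex structures}\label{good}

Orient $\LL$ so that its double points are positive.

\begin{prop}\label{model}
There are an arbitrarily small compact neighborhood $U$ of $\LL$, an integrable complex structure $J_U$ on $U$, and a closed $2$-form $\eta$ supported in the interior of $U$, such that:
\begin{enumerate}
\item the oriented spheres $L_i$ are holomorphic, and are the only closed irreducible curves in $U$;
\item $\omega(v,J_Uv)\geq0$ on $U$, and $\omega$ tames $J_U$ on $U\setminus\LL$;
\item $\omega_\epsilon=\omega+\epsilon\eta$ tames $J_U$ for all small $\epsilon>0$.
\end{enumerate}
\end{prop}

\begin{proof}
We may assume $\LL$ is connected. Let $X$ be the minimal resolution of the corresponding singularity $\CC^2/G\subset\CC^3$, where $G\subset SU(2)$. Let $q:X\to\CC^3$ be the natural map and $\Omega$ the holomorphic symplectic form of $X$. Put
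$$\omega_0=\operatorname{Re}\Omega+q^*\omega_{std}.$$
The second summand is a non-negative $(1,1)$-form, so $\omega_0^2=(\operatorname{Re}\Omega)^2+(q^*\omega_{std})^2>0$. Thus $\omega_0$ is symplectic and induces the complex orientation. Both summands vanish on the exceptional curves, which therefore form an ADE configuration for $\omega_0$.

By Lemma \ref{soft} we can identify a neighborhood $U$ of $\LL$ with the preimage under $q$ of a small closed ball. Then (1) holds because $q$ contracts every closed curve. Property (2) holds because $\omega_0(v,J_Uv)=|dq(v)|^2$.

Let $\kappa$ be a K\"ahler form on $X$. Since $U\setminus\LL\simeq S^3/G$, we have $\kappa=d\lambda$ there. Take a function $\chi$ equal to $1$ near $\LL$ and supported in the interior of $U$. Let $\eta=d(\chi\lambda)$, extended over $\LL$ by $\kappa$. Near $\LL$ the form $\omega_\epsilon$ tames $J_U$ for all $\epsilon>0$. On the rest of $U$ it does so for small $\epsilon$, by (2).
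\end{proof}

Let $\JJ$ be the space of almost complex structures on $M$ which equal $J_U$ on $U$ and are $\omega$-tame on $M\setminus\LL$. It is non-empty and connected, and all its members are $\omega_\epsilon$-tame. If $\LL$ is empty, then $\omega_\epsilon=\omega$ and $\JJ$ is the space of all tame structures.

\begin{lemma}\label{perturb}
Let $J\in\JJ$, let $Z$ be an embedded $J$-curve other than the $L_i$, and let $Q\subset\LL$ be finite. Then $Z$ can be perturbed to an $\omega$-symplectic surface which misses $Q$ and meets every $L_i$ transversely and positively.
\end{lemma}

\begin{proof}
Near each of the finitely many points of $Z\cap\LL$, translate $Z$ by a small generic vector in a holomorphic chart. Cut off the translation on an annulus of $Z$ disjoint from $\LL$. The new surface $Z'$ has the required intersections. It is $\omega$-symplectic on the annuli and holomorphic elsewhere. Hence $\omega|_{Z'}$ is non-negative and vanishes at no more than finitely many points.

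Choose a $1$-form $\beta$ on $M$ with $d\beta|_{Z'}>0$ at these points. The flow $\phi_s$ of the vector field $\omega$-dual to $\beta$ satisfies $\phi_s^*\omega=\omega+s\,d\beta+O(s^2)$. So $\phi_s(Z')$ is symplectic for small $s>0$, and it still has the required intersections.
\end{proof}

\subsection{Chains of spheres}\label{chains}

We recall the model from \cite{KS}, Section 6. Give
$$Y=\{(x,y,z)\in\CC^3: xy=(z-1)(z-2)\cdots(z-n-1)\}$$
the standard symplectic form, and call $1,\dots,n+1\in\CC$ the marked points. If $\gamma$ is a smooth embedded arc meeting the marked points exactly at its two ends, then
$$\Sigma_\gamma=\{(x,y,z)\in Y: z\in\gamma,\ |x|=|y|\}$$
is a Lagrangian sphere. It is oriented by the direction of $\gamma$ and the circle action $(e^{it}x,e^{-it}y,z)$. A smooth embedded arc which begins and ends at marked points and passes through all of them splits into $n$ such arcs. The spheres over these arcs form a chain, which depends smoothly on the arc.

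By Lemma \ref{soft}, a neighborhood of any chain in $M$ can be identified with a neighborhood of the chain over $[1,n+1]$. For a thin open disc $D\supset[1,n+1]$, this neighborhood contains $\{z\in D,\ |x|=|y|\}$. The circle orbits in this set collapse over the marked points. Taking preimages therefore defines a homomorphism
\begin{equation}\label{hom}
H_1(D,\{1,\dots,n+1\})\to H_2(M;\ZZ),\qquad[\gamma]\mapsto[\Sigma_\gamma].
\end{equation}

\begin{prop}\label{collapse}
Let $\LL$ be a chain and $A\in H_2(M;\ZZ)$. In any neighborhood of $\LL$ there are a chain $S$ coherent with $A$, a finite set $Q\subset S$, and a smooth family of chains $\LL^\delta$, $0<\delta\leq1$, with $\LL^1=\LL$, having the following property. If a surface in the class $A$ misses $Q$ and meets the spheres of $S$ transversely and positively, then it meets every sphere of $\LL^\delta$ minimally for all small $\delta$.
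\end{prop}

\begin{proof}
By \eqref{hom} there are integers $a_1,\dots,a_{n+1}$ such that $A\cdot\Sigma_\gamma=a_i-a_j$ whenever $\gamma\subset D$ runs from $i$ to $j$. Let $b_1\geq\dots\geq b_{n+1}$ be their decreasing rearrangement, and choose a permutation $\sigma$ with $a_k=b_{\sigma(k)}$.

Take smooth real functions $\varphi$ on $[1,n+1]$ and $m$ on $\RR$ with $\varphi(k)=\sigma(k)$, $m(\sigma(k))=k$, and $\varphi'\neq0$ away from the integers. For $0<\delta\leq 1$ put
$$\Gamma^\delta(t)=\varphi(t)+i\delta\bigl(t-m(\varphi(t))\bigr),\qquad 1\leq t\leq n+1.$$
This is a smooth embedded arc, since it is the image of the graph $\{(\varphi(t),t)\}$ under a diffeomorphism of the plane. It passes through $\sigma(1),\dots,\sigma(n+1)$ in this order.

Choose a diffeomorphism $f:\CC\to D$ taking $\Gamma^1$ onto $[1,n+1]$ with $f(\sigma(k))=k$. Let $\LL^\delta$ be the chain over $f(\Gamma^\delta)$, so that $\LL^1=\LL$. Let $S$ consist of the spheres $S_l$ over the arcs $f([l,l+1])$, and let $Q=\{(0,0,j):1\leq j\leq n+1\}$.

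We have $A\cdot S_l=b_l-b_{l+1}\geq0$. By \eqref{hom}, $[S_l]+[S_{l+1}]$ is the class of a Lagrangian sphere, so it has square $-2$ and $S_l\cdot S_{l+1}=1$. Thus $S$ is coherent with $A$.

The $k$-th piece of $\Gamma^\delta$ is the graph of $\delta h_k$ over the interval between $\sigma(k)$ and $\sigma(k+1)$. Here $h_k$ is a fixed continuous function, smooth in the interior of the interval. As $\delta\to0$, the $k$-th sphere of $\LL^\delta$ therefore converges in the Hausdorff sense to the union of the $S_l$ with $[l,l+1]$ in this interval. Away from $Q$ the convergence is smooth and has multiplicity one. The orientations of these $S_l$ are all preserved if $\sigma(k)<\sigma(k+1)$, and all reversed otherwise. Hence, for small $\delta$, a surface as in the statement meets the $k$-th sphere transversely, in points of a single sign.
\end{proof}

\section{Embedded pseudo-holomorphic submanifolds}\label{curves}

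In this section $A$ is a fixed class and $d=d(A)$. We let $\LL$ be an ADE configuration, possibly empty, \emph{all} of whose components are coherent with $A$, and orient it accordingly. We use $U$, $\JJ$ and $\omega_\epsilon$ from Section \ref{good}. Areas are measured with $\omega_\epsilon$.

\subsection{Singular cycles}

A \emph{$J$-cycle} is a positive integral combination of distinct irreducible $J$-curves with connected support. It is \emph{smooth} if it is a single embedded curve of multiplicity one, and \emph{singular} otherwise. We use the following standard facts (see \cite{MS}, \cite{Wendl}, and \cite{McDuff} for the last).

\begin{itemize}
\item A simple curve of genus $h$ in a class $B$ has index $2(h-1-K_\omega(B))\leq2d(B)$, with equality exactly when it is embedded.
\item The simple curves meeting a given open set can be made Fredholm regular by perturbing $J$ in that set. The same holds with finitely many point constraints, and for paths of $J$. Regular moduli spaces are canonically oriented.
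\item If $J_n\to J$, a sequence of smooth $J_n$-cycles in the class $A$ has a subsequence converging to a $J$-cycle, as currents and in the Hausdorff sense. If the limit is smooth, so is the convergence.
\item $\EE_\omega$ is invariant under deformation of $\omega$. Each of its classes is represented by a $J$-cycle for every tame $J$, and by an embedded sphere for generic $J$.
\end{itemize}

We assume throughout that
\begin{equation}\label{standing}
A\cdot E\geq0\ \text{ for all }E\in\EE_\omega\setminus\{A\},\quad\text{and}\quad A^2>0\ \text{ or }\ K_\omega(A)<0.
\end{equation}
This holds if $A$ is the class of a symplectic surface $C$ with $K_\omega(A)<0$. Indeed, by adjunction either $A^2\geq0$ or $A\in\EE_\omega$. In the first case, make $C$ holomorphic and intersect it with a cycle representing $E$. In the second, represent both $A$ and $E$ by embedded spheres for a generic $J$.

Call $J\in\JJ$ \emph{regular} if all simple $J$-curves of area at most $\omega_\epsilon(A)$, other than the $L_i$, are Fredholm regular. All such curves leave $U$. Hence regular structures are dense in $\JJ$, and any two are joined by a \emph{regular path}, along which the parametrized moduli spaces of these curves are cut out transversely. Since indices are even, these curves have non-negative index along a regular path as well.

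\begin{lemma}\label{dimension}
For regular $J$, the singular $J$-cycles in the class $A$ are parametrized by countably many manifolds of dimension at most $2d-2$. Along a regular path the bound is $2d-1$.
\end{lemma}

\begin{proof}
Write a singular cycle as $Z=\sum m_iZ_i+\Lambda$, where $\Lambda$ is a combination of spheres of $\LL$ and the $Z_i$ are the other components. There is at least one $Z_i$, by \eqref{standing}, since $\Lambda^2\leq0$ and $K_\omega(\Lambda)=0$. We must show that the indices of the $Z_i$ add up to at most $2d-2$. If $Z=Z_1$, then $Z_1$ is not embedded and this is clear. So assume $Z\neq Z_1$.

Put $d_i=d([Z_i])\geq0$. If $Z_i^2\geq0$, then $A\cdot Z_i\geq0$ by positivity of intersections. If $Z_i^2<0$, then $d_i\geq0$ and adjunction force $Z_i$ to be an embedded $(-1)$-sphere. Its area is less than that of $A$, so again $A\cdot Z_i\geq0$, by \eqref{standing}. Also $A\cdot\Lambda\geq0$ by coherence. Expanding $2d=A\cdot Z-K_\omega(Z)$ gives
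$$2d-2\sum d_i=A\cdot\Bigl(Z-\sum Z_i\Bigr)+2\sum(m_i-1)d_i+\sum Z_i\cdot(Z-m_iZ_i).$$
All three terms on the right are non-negative.

If the support of $Z$ is reducible, the last term is positive by connectedness. Otherwise $Z=mZ_1$ with $m\geq2$, and $A^2=mA\cdot Z_1\geq0$. If $A^2>0$, the first term is positive. If $A^2=0$, then $K_\omega(A)<0$, so $d_1>0$ and the second term is positive. In every case $\sum d_i\leq d-1$.
\end{proof}

\subsection{Counting curves in an isotopy class}

Besides point constraints we need circle-valued ones, which matter when $b_1(M)>0$. Fix a smooth singular $2$-cycle $Z_*$ in the class $A$. For a closed $3$-form $\rho$ with integral periods and a $J$-cycle $Z$ in the class $A$, put
$$v_\rho(Z)=\int_V\rho\ \in\RR/\ZZ,\qquad\partial V=Z-Z_*.$$
This does not depend on the integral chain $V$, and it is smooth along smooth families of cycles. It is also continuous under the convergence above, because $Z_n-Z$ then bounds chains whose mass tends to zero \cite{FF}.

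Consider pairs $(J,Z)$, where $J\in\JJ$ and $Z$ is a smooth $J$-cycle in the class $A$. An \emph{isotopy class} $\cC$ is an equivalence class of such pairs under smooth paths. For regular $J$, let $\MM_r(J,\cC)$ be the space of tuples $(Z,z_1,\dots,z_r)$ with $(J,Z)\in\cC$ and $z_i\in Z$. It is an oriented manifold of dimension $2d+2r$. Given forms $\rho_1,\dots,\rho_k$, define
$$e:\MM_r(J,\cC)\to M^r\times T^k,\qquad e=(z_1,\dots,z_r,v_{\rho_1}(Z),\dots,v_{\rho_k}(Z)).$$

The limit set of $e$ is covered by singular cycles with $r$ marked points. By Lemma \ref{dimension}, $e$ is a pseudocycle, so it defines an integral homology class (\cite{MS}, Section 6.5, and \cite{Zinger}). A regular path gives a bordism of pseudocycles, since the pairs belonging to $\cC$ form an open and closed subset of the parametrized moduli space. Thus the class does not depend on $J$. Replacing $\rho$ by $\rho+d\beta$ does not change it either, by the homotopy $v_\rho(Z)+s\int_{Z-Z_*}\beta$.

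When $k=2j$ and $r=d-j$, the source and target of $e$ have the same dimension. We denote the degree by $n_\cC(\rho_1,\dots,\rho_{2j})$. We may take the $\rho_i$ to be integral combinations of fixed forms representing a basis of $H^3(M;\ZZ)$ modulo torsion. Then $e$ factors through a fixed pseudocycle in $M^r\times T^{b_3(M)}$, followed by a homomorphism of tori. Hence the degree is multilinear and alternating, and it defines a linear map
$$n_\cC:\Lambda^{2j}H^3(M;\QQ)\to\QQ,\qquad 0\leq j\leq d.$$

Poincar\'e duality identifies $\Lambda^2H^3(M;\QQ)$ with the space of alternating forms on $H^1(M;\QQ)$. Let $\vartheta$ correspond to the form $(a,b)\mapsto\langle a\cup b,A\rangle$, and set
$$\Phi(\cC)=\sum_{j=0}^d\frac{(-1)^j}{j!}\,n_\cC(\vartheta^j).$$
When $b_1(M)=0$, this is simply the signed number of curves of $\cC$ through $d$ generic points.

\begin{prop}\label{count}
Suppose $K_\omega(A)<0$ and $C\subset M\setminus U$ is a symplectic surface in the class $A$. There is $J\in\JJ$ making $C$ holomorphic such that, for every isotopy class $\cC$,
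$$\Phi(\cC)=\begin{cases}1&\text{if }(J,C)\in\cC,\\0&\text{otherwise.}\end{cases}$$
\end{prop}

The proof occupies the next two subsections.

\subsection{Divisors on a fixed surface}

Let $g$ be the genus of $C$ and $N=A^2$. By adjunction,
$$d=N+1-g,\qquad N\geq2g-1,\qquad d\geq g.$$
Choose a complex structure on $C$ and a holomorphic structure on its symplectic normal bundle $\pi:\nu\to C$. Identify a small closed disc bundle $W\subset\nu$ with a neighborhood of $C$ disjoint from $U$, so that $\omega$ tames the complex structure of $W$. We have $H^1(C,\nu)=0$ and $\dim H^0(C,\nu)=d$. Fix distinct points $p_1,\dots,p_d\in C$ such that no non-zero holomorphic section vanishes at all of them.

We take $J\in\JJ$ equal to the complex structure of $\nu$ on $W$, and generic outside $U\cup W$. A curve contained in $W$ represents a positive multiple of $A$. If its area is at most that of $A$, it is therefore a holomorphic section of $\nu$. Such a curve is Fredholm regular and is not a component of a singular cycle in the class $A$. Thus we can arrange that $J$ is regular. We can also arrange that the spaces of simple curves leaving $U\cup W$ and passing through any subset of the $p_i$ are cut out transversely.

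For the rest of this subsection assume $g\geq1$. A $J$-cycle $Z\neq C$ in the class $A$ does not contain $C$, by area. It therefore cuts out an effective divisor
$$\dv Z=Z\cap C\in\Sym^NC.$$
In local coordinates $(z,w)$ with $C=\{w=0\}$, the power sums of the nearby points of $\dv Z$ are the integrals $\frac1{2\pi i}\oint z^k\,dw/w$ over circles in $Z$. So $\dv$ is smooth along smooth families of cycles, and continuous at limits other than $C$. Divisors of sections lie in the linear system $|\nu|\cong\CC P^{d-1}$.

Let $\alpha$ be a harmonic $1$-form on $C$ with integral periods. Write $\alpha=df_\alpha$ with $f_\alpha:C\to\RR/\ZZ$, and define
$$u_\alpha:\Sym^NC\to\RR/\ZZ,\qquad u_\alpha(D)=\sum_{q\in D}f_\alpha(q).$$
By Abel's theorem, $u_\alpha$ is constant on $|\nu|$. The next lemma is a version of that theorem for $J$-curves in $M$.

\begin{lemma}\label{abel}
There is a closed $3$-form $\rho_\alpha$ with integral periods such that $\int_M\rho_\alpha\wedge a=\int_C\alpha\wedge a$ for all closed $1$-forms $a$, and such that
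$$v_{\rho_\alpha}(Z)-u_\alpha(\dv Z)$$
has the same value for all smooth $J$-cycles $Z\neq C$ in the class $A$.
\end{lemma}

\begin{proof}
Write $\alpha=\operatorname{Re}\phi$ with $\phi$ holomorphic, and let $w$ be a local linear fiber coordinate on $\nu$. The form
$$\Theta=\frac1{2\pi}\operatorname{Im}\Bigl(\frac{dw}{w}\wedge\pi^*\phi\Bigr)$$
is independent of the choice of $w$. It is closed on $W\setminus C$ and vanishes on holomorphic curves. Let $\chi$ be supported in the interior of $W$ and equal to $1$ near $C$, and put $\rho_\alpha=-d\chi\wedge\Theta$.

Let $V$ be a smooth $3$-chain such that $V$ and $\partial V$ are transverse to $C$. Apply Stokes' theorem to $\chi\Theta$ outside a shrinking tube around $C$. This gives
\begin{equation}\label{stokes}
\int_V\rho_\alpha=\int_{V\cap C}\alpha-\int_{\partial V}\chi\Theta .
\end{equation}
Taking $V$ closed shows that $[\rho_\alpha]$ is the Gysin image of $[\alpha]$, which proves the first assertions.

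Now take $\partial V=Z-Z'$, where $Z,Z'$ are smooth $J$-cycles transverse to $C$. The last integral in \eqref{stokes} vanishes, since $Z$ and $Z'$ are holomorphic in $W$. The boundary of $V\cap C$ is $\dv Z-\dv Z'$, so
$$v_{\rho_\alpha}(Z)-v_{\rho_\alpha}(Z')=u_\alpha(\dv Z)-u_\alpha(\dv Z').$$
If there are tangencies, remove them by small local translations as in Lemma \ref{perturb}. The perturbed surfaces fail to be holomorphic only on fixed annuli away from $C$. So the integral of $\chi\Theta$ over them tends to zero with the perturbation, and the identity holds in the limit.
\end{proof}

After adding a constant to $f_\alpha$ we have $v_{\rho_\alpha}=u_\alpha\circ\dv$ on the smooth cycles other than $C$. By continuity this also holds on their singular limits. Since $C$ is a limit of non-zero sections, $v_{\rho_\alpha}(C)$ is the value of $u_\alpha$ on $|\nu|$.

Let $\alpha_1,\alpha_1',\dots,\alpha_g,\alpha_g'$ be harmonic forms giving a symplectic basis of $H^1(C;\ZZ)$. By Lemma \ref{abel},
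\begin{equation}\label{theta}
\vartheta=\sum_{i=1}^g[\rho_{\alpha_i}]\wedge[\rho_{\alpha_i'}].
\end{equation}
In $H^2(\Sym^NC;\QQ)$, let $x$ be dual to the hypersurface of divisors containing a given point, and let $\theta_i=[du_{\alpha_i}\wedge du_{\alpha_i'}]$. The following relation is where the hypothesis $K_\omega(A)<0$, in the form $d\geq g$, is essential.

\begin{lemma}[Macdonald \cite{Mac}]\label{macdonald}
$x^{d-g}\prod_{i=1}^g(x-\theta_i)=0$.
\end{lemma}

\begin{proof}
Pulling back to $C^N$ is injective on rational cohomology. There $x$ becomes the sum of the point classes of the factors, and $x-\theta_i$ becomes $-\sum_{k\neq l}\alpha_i^{(k)}\alpha_i'^{(l)}$, where superscripts indicate factors. In a non-zero monomial of the product, the $2g$ classes of degree one and the $d-g$ point classes must all lie on different factors. But $d+g=N+1$.
\end{proof}

\subsection{Computation of the count}

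\begin{proof}[Proof of Proposition \ref{count}]
Take $J$ as above. The curve $C$ passes through $p_1,\dots,p_d$, and evaluation at these points is a complex linear isomorphism on $H^0(C,\nu)$. So $C$ is a regular solution of these $d$ point constraints, with sign $+1$.

If $g=0$, then $\vartheta=0$ and $d=N+1$. By positivity of intersections, no other cycle in the class $A$ passes through all the $p_i$, and the proposition follows.

Suppose $g\geq1$. A sequence in $\MM_0(J,\cC)\setminus\{C\}$ which leaves every compact subset has a subsequence converging to a singular cycle or to $C$. In the second case it eventually consists of sections. The limit set of
$$\dv:\MM_0(J,\cC)\setminus\{C\}\to\Sym^NC$$
is thus covered by $|\nu|$ and the divisors of singular cycles. Both have dimension at most $2d-2$. Hence $\dv$ is a pseudocycle and defines a class $P\in H_{2d}(\Sym^NC)$.

For $I\subset\{1,\dots,g\}$ put $j=|I|$, $r=d-j$ and $\theta_I=\prod_{i\in I}\theta_i$. Let $\rho_I$ be the list of forms $\rho_{\alpha_i},\rho_{\alpha'_i}$ with $i\in I$. Let $u_I$ and $v_I$ be the corresponding maps to $T^{2j}$. We claim that
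\begin{equation}\label{compare}
n_\cC(\rho_I)=\langle x^r\theta_I,P\rangle+
\begin{cases}1&\text{if }I=\emptyset\text{ and }(J,C)\in\cC,\\0&\text{otherwise.}\end{cases}
\end{equation}

By Lemma \ref{dimension} and the choice of $J$, the singular cycles through $p_1,\dots,p_r$ have dimension at most $2j-2$. In particular there are none when $j=0$. The smooth cycles through these points which leave $W$ form a manifold of dimension $2j$. When $j>0$, use Sard's theorem to choose $t\in T^{2j}$ such that:
\begin{itemize}
\item $t$ is not the value of $u_I$ on $|\nu|$, nor the value of $v_I$ on a singular cycle through $p_1,\dots,p_r$;
\item $t$ is a regular value of $v_I$ on the manifold just described, and of $u_I$ on the submanifold $\{D\geq p_1+\dots+p_r\}$ of $\Sym^NC$.
\end{itemize}
When $j=0$ the torus is a point and no choice is needed.

Then $(p_1,\dots,p_r,t)$ is a regular value of $e$ lying outside its limit set. The closed submanifold
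$$X_I=\{D\in\Sym^NC: D\geq p_1+\dots+p_r,\ u_I(D)=t\}$$
is dual to $x^r\theta_I$ and misses the limit set of $\dv$. For $j=0$ this uses the choice of the $p_i$. By Lemma \ref{abel}, a smooth cycle $Z\neq C$ contributes to $e^{-1}(p_1,\dots,p_r,t)$ if and only if $\dv Z\in X_I$. The curve $C$ itself contributes exactly when $j=0$ and $(J,C)\in\cC$.

It remains to compare transversality and signs at such a $Z\neq C$. Take coordinates $(z,w)$ centered at $p_i$ with $C=\{w=0\}$. A smooth family $Z_s$ with $Z_0=Z$ is given near $p_i$ by holomorphic equations $h_s=0$ with $dh_0\neq0$. The hypersurface $\{D\ni p_i\}$ has the local equation $\prod z(q)=0$, the product being taken over the points $q\in D$ near $p_i$. By Weierstrass preparation, at $D=\dv Z_s$ this product is $h_s(0,0)$ times a nowhere vanishing function of $s$. Its derivative at $s=0$ is therefore the normal velocity of $Z_s$ at $p_i$, up to a fixed complex linear isomorphism. Thus transversality and sign are determined in both counts by the same linear map
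$$T_Z\MM_0(J,\cC)\to\bigoplus_{i=1}^r\bigl(T_{p_i}M/T_{p_i}Z\bigr)\oplus\RR^{2j},$$
given by evaluation and $dv_I$. This proves \eqref{compare}.

By \eqref{theta}, $\Phi(\cC)=\sum_I(-1)^{|I|}n_\cC(\rho_I)$. By Lemma \ref{macdonald}, $\sum_I(-1)^{|I|}x^{d-|I|}\theta_I=0$. Summing \eqref{compare} with these signs finishes the proof.
\end{proof}

\begin{cor}\label{sweep}
Let $A$ be the class of a symplectic surface in $(M,\omega)$, with $K_\omega(A)<0$. Then there are $0\leq j\leq d$ and forms $\rho_1,\dots,\rho_{2j}$ with the following property:
\begin{quote}
$(*)$ For every tame $J$ and every $(q_1,\dots,q_{d-j},t)\in M^{d-j}\times T^{2j}$, there is a $J$-cycle $Z$ in the class $A$ through the $q_i$ with $(v_{\rho_1}(Z),\dots,v_{\rho_{2j}}(Z))=t$.
\end{quote}
\end{cor}

\begin{proof}
Apply Proposition \ref{count} with $\LL$ empty. Some degree $n_\cC(\rho_1,\dots,\rho_{2j})$ is non-zero, so the corresponding map $e$ has dense image for every regular $J$. Now use Gromov compactness and the continuity of the $v_{\rho_i}$.
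\end{proof}

\section{Minimal intersection}

\begin{proof}[Proof of Theorem \ref{unique}]
Since $A\cdot L_i=0$ for all $i$, every component of $\LL$ is coherent with $A$. Choose $U$ disjoint from $C_0\cup C_1$, and let $J_0,J_1$ be given by Proposition \ref{count} for $C_0,C_1$. The isotopy class $\cC$ of $(J_0,C_0)$ has $\Phi(\cC)=1$. Since $\Phi$ does not depend on the surface used to compute it, $\cC$ also contains $(J_1,C_1)$.

We obtain a smooth path of embedded $J_t$-curves $C_t$ with $J_t\in\JJ$. None of them is a sphere of $\LL$, since $K_\omega(A)\neq0$. By positivity of intersections they are disjoint from $\LL$, and so they are $\omega$-symplectic. Lemma \ref{soft}(2) gives the Hamiltonian isotopy.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{general}]
In the case of Theorem \ref{main} put $A=[C]$. In both cases \eqref{standing} holds.

Apply Proposition \ref{collapse} to each chain of $\LL$, in disjoint neighborhoods, and leave the other components unchanged. We obtain an ADE configuration $S$ all of whose components are coherent with $A$, a finite set $Q\subset S$, and a family of ADE configurations $\LL^\delta$ with $\LL^1=\LL$. Form $\JJ$ and $\omega_\epsilon$ for the configuration $S$.

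For small $\epsilon$, the class $A$ has property $(*)$ in $(M,\omega_\epsilon)$. In the case of Theorem \ref{main}, $C$ is $\omega_\epsilon$-symplectic and Corollary \ref{sweep} applies. In the case of Theorem \ref{general}, $GT(A)$ is unchanged by the deformation. The hypotheses then give, for generic tame $J$, a connected embedded curve through $d$ generic points (\cite{MO}, Section 2.1). Gromov compactness yields $(*)$ with $j=0$.

Choose a regular $J\in\JJ$. By Lemma \ref{dimension}, the singular $J$-cycles with $d-j$ marked points have dimension at most $4d-2j-2$. Their images cannot cover $M^{d-j}\times T^{2j}$, which has dimension $4d-2j$. Hence $(*)$ provides a smooth $J$-cycle in the class $A$. By \eqref{standing} it is not a sphere of $S$.

Lemma \ref{perturb} turns this curve into an $\omega$-symplectic surface $C'$ which misses $Q$ and meets the spheres of $S$ transversely and positively. By Proposition \ref{collapse}, $C'$ meets every sphere of $\LL^\delta$ minimally for small $\delta$. By Lemma \ref{soft}(2) there is a Hamiltonian diffeomorphism $\psi$ with $\psi(\LL^\delta)=\LL$. Then $\psi(C')$ is a symplectic surface in the class $A$ meeting every sphere of $\LL$ minimally. This proves Theorem \ref{general}.

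In the case of Theorem \ref{main}, $\psi(C')$ is Hamiltonian isotopic to $C$, by Theorem \ref{unique} applied with the empty configuration.
\end{proof}

\section{Failure of minimal intersection}

\subsection{Surfaces with $K_\omega\geq0$}

We construct a Lagrangian sphere and a symplectic surface whose two intersection points cancel in $M$ but not in a double cover. Let $F$ be the flat torus of area one.

\begin{lemma}\label{cap}
Let $c\subset F$ be a closed geodesic. There is a closed symplectic $4$-manifold containing $F\times D^2$, with the product form and $D^2$ a small disc, and a Lagrangian disc with boundary $c\times\{0\}$ which meets $F\times D^2$ in $c\times(\text{a radius})$.
\end{lemma}

\begin{proof}
Take a rational elliptic surface with nodal singular fibers, and a K\"ahler form giving the fibers area one. Take a Lefschetz thimble ending on a regular fiber. Its boundary is non-separating, so by Moser's theorem we can identify the fiber symplectically with $F$ and the boundary with $c$.

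Choose a base coordinate in which the vanishing path ends along the real axis, and trivialize near the fiber by radial parallel transport. Then $c\times(\text{real diameter})$ is Lagrangian and contains the end of the thimble. After multiplying the base coordinate by a positive function on $F$, the symplectic form agrees with the product form at points of $F\times\{0\}$. Both forms vanish on $c\times(\text{real diameter})$. So does the primitive of their difference given by the radial homotopy formula. The Moser isotopy therefore preserves this annulus and fixes $F\times\{0\}$, which gives the required neighborhood.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}(1)]
Let $B$ be another torus, and give $B\times F$ a product form. Let $\alpha\subset B$ be a short arc. Let $\beta$ be an embedded arc which crosses $\alpha$, runs once around $B$, passes around an end of $\alpha$, and crosses $\alpha$ again in the opposite direction. Thus $\alpha\cap\beta$ consists of two points of opposite signs, and $\alpha\cup\beta$ contains a loop $\ell$ which is non-zero in $H_1(B;\ZZ/2)$. Let $\gamma_0,\dots,\gamma_g$ be small disjoint circles around one end of $\alpha$, each crossing $\alpha$ once and missing $\beta$. Let $a,b\subset F$ be closed geodesics meeting once.

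Form the symplectic sum \cite{Gompf} along the four fibers over the ends of the arcs, using very small gluing regions. At the ends of $\alpha$ use the manifold of Lemma \ref{cap} with $c=b$, and at the ends of $\beta$ use it with $c=a$. We take the arcs to be radial near their ends. The gluing map preserves radial lines, so the Lagrangian annuli $\alpha\times b$ and $\beta\times a$ close up to Lagrangian spheres $S$ and $L$ in the sum $M$. Collapsing the summands gives a continuous map $M\to B$.

The tori $T_i=\gamma_i\times a$ are Lagrangian, pairwise disjoint, and disjoint from $L$. Each meets $S$ transversely once, and we orient it so that $S\cdot T_i=1$. The spheres $S$ and $L$ meet transversely in two points of opposite signs.

The class dual to $[S]+3[T_0]$ has period $1$ on $S$ and on each $T_i$, and period $0$ on $L$. It has a representative $\eta$ which restricts to area forms on $S$ and the $T_i$, and to zero on $L$. Indeed, any representative differs from the desired restrictions by exact forms on these surfaces. Their primitives extend to a single $1$-form on $M$, because the surfaces have only transverse double points. For the form $\omega+\epsilon\eta$ with $\epsilon>0$ small, $L$ is Lagrangian while $S$ and the $T_i$ are symplectic. By adjunction the canonical class vanishes on $S$ and the $T_i$.

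Make the positive double points of $S\cup T_1\cup\dots\cup T_g$ orthogonal (\cite{Gompf}, Lemma 2.3) and smooth them. The result is a symplectic surface of genus $g$ on which the canonical class vanishes. Blow up $k$ small balls centered on it and away from $L$, and let $C$ be the proper transform. Then $C$ has genus $g$, the canonical class takes the value $k$ on it, and $C\cdot L=0$.

Pull back a double cover of $B$ to which $\ell$ does not lift. Since $C$ maps into a disc in $B$, it has a lift $\widetilde C$. The sphere $L$ has two lifts. By the choice of the cover, the two points of $\widetilde C$ over $C\cap L$ lie on different lifts of $L$. So $\widetilde C$ has intersection number $\pm1$ with each of them. Any homotopy of $C$ lifts to a homotopy of $\widetilde C$, and therefore cannot make $C$ disjoint from $L$.
\end{proof}

\subsection{Two Lagrangian spheres}

\begin{proof}[Proof of Theorem \ref{sharp}(2)]
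Let $H,E_1,\dots,E_4$ be the standard homology basis of the monotone $\CC P^2\#4\overline{\CC P}^2$, and let $C$ be a symplectic sphere in the class $H-E_1-E_2$. Since the $E_i$ have equal areas, there is a chain of Lagrangian spheres in the classes $E_1-E_2$, $E_2-E_3$, $E_3-E_4$ (\cite{DLW}, Corollary 1.5).

Use the model of Section \ref{chains} near this chain. Up to an overall sign, \eqref{hom} sends an arc from $i$ to $j$ to $E_i-E_j$. Choose arcs in $D$ from $1$ to $2$ and from $3$ to $4$ which cross transversely at one interior point. The spheres $L$ and $L'$ over them meet along a circle, and $C\cdot L=C\cdot L'=0$.

The union of the two arcs contains a path from $1$ to $3$. Hence $L\cup L'$ supports a cycle in the class $E_1-E_3$. Since $[C]\cdot(E_1-E_3)=1$, every surface homologous to $C$ meets $L\cup L'$.
\end{proof}

\begin{thebibliography}{99}
\setlength{\itemsep}{0ex}

\bibitem{Biran} P. Biran, \textit{A stability property of symplectic packing}, Invent. Math. 136 (1999), 123--155.

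\bibitem{BLW} M. S. Borman, T.-J. Li, W. Wu, \textit{Spherical Lagrangians via ball packings and symplectic cutting}, Selecta Math. 20 (2014), 261--283.

\bibitem{DS} S. Donaldson, I. Smith, \textit{Lefschetz pencils and the canonical class for symplectic four-manifolds}, Topology 42 (2003), 743--785.

\bibitem{DLW} J. Dorfmeister, T.-J. Li, W. Wu, \textit{Stability and existence of surfaces in symplectic 4-manifolds with $b^+=1$}, arXiv:1407.1089.

\bibitem{Evans} J. Evans, \textit{Lagrangian spheres in Del Pezzo surfaces}, J. Topol. 3 (2010), 181--227.

\bibitem{FF} H. Federer, W. Fleming, \textit{Normal and integral currents}, Ann. of Math. 72 (1960), 458--520.

\bibitem{Gompf} R. Gompf, \textit{A new construction of symplectic manifolds}, Ann. of Math. 142 (1995), 527--595.

\bibitem{Hind} R. Hind, \textit{Lagrangian spheres in $S^2\times S^2$}, Geom. Funct. Anal. 14 (2004), 303--318.

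\bibitem{KS} M. Khovanov, P. Seidel, \textit{Quivers, Floer cohomology, and braid group actions}, J. Amer. Math. Soc. 15 (2002), 203--271.

\bibitem{LLS} J. Li, Y. Li, H.-Y. Sun, \textit{Symplectic isotopy of nodal plane curves and fillings of transverse links}, arXiv:2612.45384.

\bibitem{LW} T.-J. Li, W. Wu, \textit{Lagrangian spheres, symplectic surfaces and the symplectic mapping class group}, Geom. Topol. 16 (2012), 1121--1169; arXiv:1012.4146.

\bibitem{Mac} I. G. Macdonald, \textit{Symmetric products of an algebraic curve}, Topology 1 (1962), 319--343.

\bibitem{McDuff} D. McDuff, \textit{The structure of rational and ruled symplectic 4-manifolds}, J. Amer. Math. Soc. 3 (1990), 679--712.

\bibitem{MO} D. McDuff, E. Opshtein, \textit{Nongeneric $J$-holomorphic curves and singular inflation}, Algebr. Geom. Topol. 15 (2015), 231--286; arXiv:1309.6425.

\bibitem{MS} D. McDuff, D. Salamon, \textit{$J$-holomorphic curves and symplectic topology}, AMS Colloquium Publications 52, 2004.

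\bibitem{ST} B. Siebert, G. Tian, \textit{On the holomorphicity of genus two Lefschetz fibrations}, Ann. of Math. 161 (2005), 959--1020.

\bibitem{Taubes} C. Taubes, \textit{Counting pseudo-holomorphic submanifolds in dimension 4}, J. Differential Geom. 44 (1996), 818--893.

\bibitem{Wel} J.-Y. Welschinger, \textit{Effective classes and Lagrangian tori in symplectic four-manifolds}, J. Symplectic Geom. 5 (2007), 9--18.

\bibitem{Wendl} C. Wendl, \textit{Holomorphic curves in low dimensions}, Lecture Notes in Math. 2216, Springer, 2018.

\bibitem{Zinger} A. Zinger, \textit{Pseudocycles and integral homology}, Trans. Amer. Math. Soc. 360 (2008), 2741--2765.

\end{thebibliography}
\end{document}
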